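\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}

\begin{document}

\title[Small unitary representations of mapping class groups]
{The smallest unitary representations of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_g$ be the mapping class group of the closed orientable surface of genus
$g\geq 2$. We show that the least $n$ for which some homomorphism
$M_g\to PU(n)$ has infinite image is the dimension of the Fibonacci quantum
representation. For $g\geq 3$ and $n<4^{g-1}$, every such homomorphism is a
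multiple of the Fibonacci representation or of its complex conjugate. We also
compute the least dimension of a non-trivial unitary representation of $M_g$.
\end{abstract}

\maketitle

\section{Introduction and statements}

Let $\Sigma_g$ be the closed orientable surface of genus $g$ and $M_g$ its
mapping class group. The unitary $SO(3)$ quantum representation of level $5$,
or \emph{Fibonacci representation}, is a homomorphism $\Phi_g:M_g\to PU(d_g)$,
where
\[ d_g=\Big(\frac{5+\sqrt5}{2}\Big)^{g-1}+\Big(\frac{5-\sqrt5}{2}\Big)^{g-1}. \]
Thus $d_0=1$, $d_1=2$ and $d_g=5d_{g-1}-5d_{g-2}$, and the next values are
$5,15,50,175$. Note that $d_g<4^{g-1}$ for $g\geq 3$. The image of $\Phi_g$ is
infinite for $g\geq 2$ (see \cite{F1,FLW}). Our first result says that no other
representation of comparable size has this property.

\begin{theorem}\label{class}
Let $g\geq 3$ and $n<4^{g-1}$. A homomorphism $M_g\to PU(n)$ has infinite image
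if and only if it is conjugate to a multiple of $\Phi_g$ or to a multiple of
$\overline{\Phi}_g$.
\end{theorem}

\begin{definition}[after \cite{F2}]
Say that a group has property $F_n$ if none of its homomorphisms to $PU(n)$ has
infinite image. Let $N_g$ be the largest $N$ such that $M_g$ has property $F_n$
for all $n\leq N$.
\end{definition}

Funar proved in \cite{F2} that $\sqrt{g+1}\leq N_g<d_g$, and suggested that
$N_g$ grows exponentially. We show that his upper bound is sharp in every genus.

\begin{theorem}\label{Ng}
For every $g\geq 2$ we have $N_g=d_g-1$.
\end{theorem}

\begin{remark}
The words ``for all $n\leq N$'' are needed in the definition. By Theorem
\ref{class}, when $g\geq3$ and $n<4^{g-1}$, the group $M_g$ has property $F_n$
exactly when $d_g$ does not divide $n$.
\end{remark}

\begin{corollary}\label{min}
For $g\geq 3$, the least dimension of a non-trivial homomorphism $M_g\to U(n)$ is
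\[ \min\Big\{\frac{3^g-1}{2},\ \frac{(2^g-1)(2^g-2)}{6}\Big\}, \]
that is, $7$ for $g=3$, $35$ for $g=4$ and $(3^g-1)/2$ for $g\geq 5$. For
$g\geq 4$, the least dimension of a non-trivial homomorphism $M_g\to PU(n)$ is
$2^g$.
\end{corollary}

After \cite{F2}, Franks and Handel \cite{FH} and Korkmaz \cite{Ko} showed that
linear representations of $M_g$ of dimension less than $2g$ are trivial for
$g\geq3$. For $g\geq4$, linear representations were classified up to dimension
$3g-3$ in \cite{KSZZ} and up to dimension $4g-4$ by Brevidelli \cite{Br}. The
closest earlier result is \cite[Corollary 6.3]{Br}: a non-trivial homomorphism
$M_g\to U(n)$ has $n\geq 7\cdot 2^{g-3}$. Through the adjoint representation it
gives a lower bound of order $2^{g/2}$ for $N_g$. Question 3 of \cite{Br} asks
whether $n<(3^g-1)/2$ can occur for $g\geq4$. By Corollary \ref{min} it occurs
for $g=4$ only. Godfard \cite{Go} proved that Fibonacci representations are
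locally rigid, and Theorem \ref{class} is a global counterpart in the unitary
setting.

The proof studies the joint eigenvalues of commuting Dehn twists. If two
disjoint twists, suitably normalized, have a joint eigenvalue $(\lambda,\mu)$
with $1,\lambda,\mu$ distinct, then each handle multiplies the dimension by at
least $4$. Otherwise twists have only two eigenvalues, and the lantern relation
leaves only finite groups and $\Phi_g$. The idea of applying the lantern
relation on an eigenspace of a twist comes from \cite{Ko}, and our normalization
of lifts is that of \cite{Ge,MR}. The role of the number $4$, and of the
Temperley--Lieb relations below it, is modelled on Jones's index theorem
\cite{Jo1}.

\begin{remark}
The proof shows that every homomorphism $M_g\to U(n)$ with $g\geq3$ and
$n<4^{g-1}$ has finite image. The adjoint of $\Phi_g$ is a linear representation
of dimension $d_g^2-1$ with infinite image. We do not determine the exact
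threshold for $U(n)$, nor the one for finite index subgroups of $M_g$.
\end{remark}

\section{Proof of Theorem \ref{class}}

Write $\Sigma=\Sigma_g$ and let $\rho:M_g\to PU(V)$ be a homomorphism, with $V$
finite dimensional. A \emph{lift} of $f\in M_g$ is a unitary operator
representing $\rho(f)$. Curves are simple, closed, unoriented and taken up to
isotopy, and $T_c$ is the Dehn twist along $c$. We use freely the change of
coordinates principle and the standard generators and relations of mapping
class groups \cite{FM}. In particular, the mapping class group of a compact
surface of genus at least $2$ is generated by twists along nonseparating curves,
and it is perfect in genus at least $3$.

\subsection{Lifting Dehn twists}

Two disjoint curves in a connected surface form a \emph{good pair} if their
union does not separate it.

\begin{lemma}\label{lift}
Let $g\geq2$. Either $g\leq 3$ and the lifts of $T_u$ and $T_v$ anticommute for
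every good pair $(u,v)$, or there are lifts $t_c$ of the twists along all
nonseparating curves such that
\begin{equation}\label{equiv}
\tilde f\,t_c\,\tilde f^{-1}=t_{f(c)}
\end{equation}
for every lift $\tilde f$ of every $f\in M_g$.
\end{lemma}
\begin{proof}
Fix a nonseparating curve $a$ and a lift $t_a$. The commutator
$\varepsilon(f)=[\tilde f,t_a]$ is a character of the stabilizer of $a$. If it
is trivial, then (\ref{equiv}) defines the $t_c$. The stabilizer is generated by
$T_a$, the $T_c$ with $(a,c)$ a good pair, and $(T_aT_b)^3$, where $b$ meets $a$
once. We can rescale a lift of $T_b$ so that the braid relation holds, so
$\varepsilon((T_aT_b)^3)=1$. The value $\varepsilon(T_c)$ is the same for all
good pairs, and it equals its inverse because a mapping class exchanges $a$ and
$c$. For $g\geq4$ it is $1$, as the mapping class group of $\Sigma$ cut along
$a$ is perfect.
\end{proof}

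We call $\rho$ \emph{twisted} in the first case and \emph{untwisted} in the
second. Until the last step of the proof we assume that $g\geq3$ and that $\rho$
is untwisted. By (\ref{equiv}) the $t_c$ satisfy the braid and commutation
relations.

Let $S\subset\Sigma$ be a compact connected subsurface of genus at least $2$,
possibly $\Sigma$ itself. We use three configurations in $S$.
\begin{itemize}
\item A \emph{good pair of pants} is one with connected complement in $S$.
\item A \emph{good chain} $(u,b,v)$ consists of a good pair $(u,v)$ and a curve
$b$ meeting each of them once. Its neighborhood has two boundary curves $x,x'$.
Both $(u,v,x)$ and $(u,v,x')$ bound good pairs of pants, and every good pair of
pants arises in this way. Some mapping class of $S$ fixes $u,b,v$ and exchanges
$x$ and $x'$.
\item A \emph{good lantern} is a four-holed sphere with connected complement in
$S$, with boundary curves $a,u,v,w$ and interior curves $x,y,z$ such that
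$T_aT_uT_vT_w=T_xT_yT_z$. Here $(u,v,x)$, $(u,w,y)$ and $(v,w,z)$ bound good
pairs of pants. We allow $a$ to be a component of $\partial S$ which is
nonseparating in $\Sigma$. Every such component belongs to a good lantern.
\end{itemize}
These configurations are also good in $\Sigma$, where each kind forms a single
$M_g$-orbit. So there is a unique way to rescale the $t_c$ by a common scalar so
that, for all good lanterns,
\begin{equation}\label{lantern}
t_at_ut_vt_w=t_xt_yt_z .
\end{equation}
We fix this normalization. There is then a scalar $\kappa$ such that, for all
good chains,
\begin{equation}\label{chain}
\Delta^2=\kappa\,t_xt_{x'},\qquad\mbox{where }\Delta=t_ut_bt_vt_ut_bt_u .
\end{equation}

Let $a_i,b_i$ ($1\leq i\leq g$) and $e_i$ ($1\leq i<g$) be the Lickorish curves.
The curve $b_i$ meets each of $a_i,e_{i-1},e_i$ once, and all other pairs are
good pairs in $\Sigma$. Let $H_i$ be a neighborhood of $a_i\cup b_i$. Let $S_h$
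be the subsurface of genus $h$ with one boundary component which contains the
$a_i,b_i$ with $i\leq h$ and the $e_i$ with $i<h$. Let $R\subset S_3$ be the
subsurface filled by $e_1,a_2,b_2,e_2,b_3,a_3$. It has genus $2$ and two
boundary components, one of which is $a_1$. The mapping class groups of
$\Sigma$, $S_h$ and $R$ are generated by the twists along the listed curves.

An \emph{$S$-module} is a non-zero subspace $W\subset V$ invariant under $t_c$
for all nonseparating curves $c$ of $S$. It is \emph{abelian} if all these $t_c$
coincide on $W$. Its \emph{eigenvalues} are those of any such $t_c$, and
$W_\lambda(c)$ denotes an eigenspace. A \emph{pattern} of $W$ is a joint
eigenvalue of the three boundary twists of a good pair of pants. By
(\ref{equiv}), the multiplicity of a pattern does not depend on the pair of
pants and is invariant under permutation of its three entries.

\begin{lemma}\label{bdry}
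Suppose that $a\subset\partial S$ is nonseparating in $\Sigma$ and that $t_a$
acts on the $S$-module $W$ by a scalar $\lambda\neq1$. Then $W$ has no abelian
submodule.
\end{lemma}
\begin{proof}
On an abelian submodule, (\ref{lantern}) reads $\lambda t_u^3=t_u^3$.
\end{proof}

\subsection{Restriction to braid groups}

If $u,b\subset S$ meet once, then $t_u,t_b$ define an action of the braid group
$B_3$ on an $S$-module $W$. We call the irreducible representations occurring in
it the \emph{types} of $W$. They do not depend on $(u,b)$. A type is
\emph{large} if its dimension is at least $2$, and a module without large types
is abelian. We write $\chi_\nu$ for the one-dimensional representation with
eigenvalue $\nu$. A good chain defines an action of $B_4$, whose irreducible
summands we call the \emph{constituents} of $W$.

\begin{lemma}\label{inv}
Let $W$ be an $S$-module without abelian submodules, and let $\chi_\nu$ be one
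of its types.
\begin{enumerate}
\item $\nu$ is an eigenvalue of a large type of $W$.
\item If $S$ is $\Sigma$, $S_h$ or $R$, then $\chi_\nu$ occurs in the
restriction to $B_3$ of a constituent of dimension at least $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails, then $W_\nu(u)=W_\nu(b)$ whenever $u$ and $b$ meet once. Any two
nonseparating curves are joined by a sequence of such steps, so $W_\nu(u)$ is an
abelian submodule. If (2) fails, then
$W_\nu(u)\cap W_\nu(b)=W_\nu(b)\cap W_\nu(v)$ for every good chain. Such moves
connect all the intersecting pairs among the generating curves listed above, so
this space is an abelian submodule.
\end{proof}

We recall the representations in which the generators have two eigenvalues
$\alpha\neq\beta$. They factor through Hecke algebras (see \cite{Jo2,We}). The
only large irreducible one for $B_3$ is the two-dimensional Burau representation
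$\pi=\pi_{\alpha,\beta}$, which is determined by $\{\alpha,\beta\}$. When it is
unitary, the $\alpha$-eigenlines of the two generators make an angle of squared
cosine $|\alpha-\beta|^{-2}<1$. In that case the irreducible representations of
$B_4$ are the following, provided $\alpha/\beta\neq\pm i$.
\[
\begin{array}{c|c|c|c|c}
 &\dim&\mbox{restriction to }B_3&\mbox{joint eigenvalues of }(t_u,t_v)&\Delta^2\\
\hline
\chi_\alpha&1&\chi_\alpha&\alpha\alpha&\alpha^{12}\\
P_\alpha&3&\pi\oplus\chi_\alpha&\alpha\alpha,\ \alpha\beta,\ \beta\alpha&\alpha^8\beta^4\\
E&2&\pi&\alpha\alpha,\ \beta\beta&\alpha^6\beta^6\\
P_\beta&3&\pi\oplus\chi_\beta&\beta\beta,\ \alpha\beta,\ \beta\alpha&\alpha^4\beta^8\\
\chi_\beta&1&\chi_\beta&\beta\beta&\beta^{12}
\end{array}
\]
If $\alpha/\beta=\pm i$, then $P_\alpha$ and $P_\beta$ are replaced by a single
two-dimensional representation $P$. It restricts to $\pi$, has joint eigenvalues
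$\alpha\beta,\beta\alpha$, and has $\Delta^2=\alpha^4\beta^8$.

\begin{lemma}\label{half}
Let $W$ be an $S$-module with eigenvalues $\alpha,\beta$. Suppose that only one
isomorphism class of its constituents has the joint eigenvalue $\alpha\alpha$.
Then $t_y=t_z$ on $W_\alpha(u)\cap W_\alpha(v)$, for every good lantern.
\end{lemma}
\begin{proof}
Choose a good chain $(u,b,v)$ whose neighborhood meets the lantern in the pair
of pants $(u,v,x)$. The operator $\Delta$ exchanges $t_u$ and $t_v$. In a
constituent it therefore preserves the $\alpha\alpha$-line, so it is a scalar on
$U=W_\alpha(u)\cap W_\alpha(v)$. The corresponding mapping class acts on the
lantern as the half twist exchanging $u$ and $v$, so it or its inverse sends $y$
to $z$. Since $t_y$ preserves $U$, the claim follows from (\ref{equiv}).
\end{proof}

\subsection{Growth of the dimension}

The first half of the proof is the following estimate.

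\begin{proposition}\label{growth}
Suppose that the twists $t_u,t_v$ of a good pair have a joint eigenvalue
$(\lambda,\mu)$ on $V$, with $1,\lambda,\mu$ distinct. Then
$\dim V\geq 4^{g-1}$.
\end{proposition}

Let $r(W)$ be the sum of the dimensions of the distinct types of $W$. We call
$W$ an \emph{$(\alpha,\beta)$-module} if each of its types is
$\pi_{\alpha,\beta}$ or $\chi_\beta$.

\begin{lemma}\label{thin}
An $S$-module $W$ without abelian submodules and with $r(W)\leq3$ is an
$(\alpha,\beta)$-module for some $\alpha,\beta$.
\end{lemma}
\begin{proof}
By Lemma \ref{inv}(1) we need only exclude that $W$ has a single type, of
dimension $3$. In that case $(t_ut_b)^3$ is a scalar $\zeta$, and for a good
chain
\[ \Delta^2=(t_ut_b)^3\,t_v\,(t_bt_u^2t_b)\,t_v=\zeta^2t_v^2t_u^{-2}. \]
Reversing the chain gives $\Delta^2=\zeta^2t_u^2t_v^{-2}$, so $t_v^2=\pm t_u^2$
on each constituent. The minus sign would make the spectrum of $t_u^2$ on the
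three-dimensional type symmetric under negation, with multiplicities, which is
impossible. Thus $t_u^2=t_v^2$ for every good pair. Taking $v$ disjoint from
$b$, we see that $t_u^2$ commutes with $t_b$. The type is then a scalar multiple
of a representation of the symmetric group on three letters, which has no
irreducible representation of dimension $3$.
\end{proof}

The next lemma shows that an $(\alpha,\beta)$-module allows only one non-trivial
value for a boundary twist.

\begin{lemma}\label{key}
Let $W$ be an $(\alpha,\beta)$-module for $S$. Let $a\subset\partial S$ be
nonseparating in $\Sigma$, and suppose that $t_a=\lambda\neq1$ on $W$. Then
\[ \lambda=\beta/\alpha\ \mbox{ if }\kappa=\alpha^4\beta^6,\qquad
\lambda=\alpha/\beta\ \mbox{ otherwise.} \]
If good pairs do not have the joint eigenvalue $\alpha\alpha$ on $W$, then
$\kappa=\alpha^4\beta^6$.
\end{lemma}
\begin{proof}
Put $\xi=\alpha/\beta$ and $\gamma=\alpha^4\beta^6/\kappa$. By Lemma \ref{bdry}
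we have $W_\alpha(u)\neq0$. The constituents are among $\chi_\beta$, $E$ and
$P_\beta$ (or $P$), so the table and (\ref{chain}) give
\begin{equation}\label{star}
t_xt_{x'}=\gamma\,t_v^2\quad\mbox{on }W_\alpha(u).
\end{equation}
Choose a good lantern with $a$ in its boundary.

Suppose first that $\alpha\alpha\beta$ is not a pattern. Then on $W_\alpha(u)$
the two other boundary twists of any good pair of pants containing $u$ agree. So
$\gamma=1$ by (\ref{star}). In the lantern we get $t_x=t_v$ and $t_y=t_w$ on
$W_\alpha(u)$, and (\ref{lantern}) becomes $t_z=\lambda\alpha$ there. Hence
$\lambda=\beta/\alpha$. This also proves the last assertion.

Suppose now that $\alpha\alpha\beta$ is a pattern. Evaluating (\ref{star}) where
$(t_v,t_x)=(\alpha,\beta)$ and where $(t_v,t_x)=(\beta,\alpha)$ gives
\[ \gamma\in\{\xi^{-1},\xi^{-2}\}\cap\{\xi,\xi^2\}. \]
So $\xi$ has order $2$, $3$ or $4$. By Lemma \ref{half} and (\ref{lantern}),
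\begin{equation}\label{sq}
\lambda\alpha^2t_w=t_xt_y^2\quad\mbox{on }U=W_\alpha(u)\cap W_\alpha(v)\neq0 .
\end{equation}
If $\xi=-1$, this says $t_x=\lambda t_w$. So $\lambda=-1$, which agrees with
both formulas.

If $\xi$ has order $3$, we claim that $\gamma\neq\xi^2$. Otherwise
$t_x=t_{x'}=\alpha$ on the $P_\beta$-isotypic part. This part is non-zero, since
the joint eigenvalue $\alpha\beta$ occurs, so $\beta\beta\alpha$ is a pattern.
But the permuted pattern $\alpha\beta\beta$ could only occur in that same part,
where $t_x=\alpha$. This proves the claim.

Thus $\gamma=\xi^{-2}\neq1$ for both orders $3$ and $4$. By (\ref{star}),
$t_x=\beta$ on $U$, and $\alpha\alpha\alpha$ is not a pattern. For order $4$ we
also get $t_x=\alpha$ on the $P$-isotypic part, so $\alpha\beta\beta$ is not a
pattern. Since $(u,w,y)$ bounds a good pair of pants, a joint eigenvalue of
$(t_w,t_y)$ on $U$ is $(\alpha,\beta)$, $(\beta,\alpha)$ or, for order $3$ only,
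$(\beta,\beta)$. Then (\ref{sq}) gives $\lambda=\xi^{-3}$, $1$ or $\xi^{-2}$
respectively. As $\lambda\neq1$, we get $\lambda=\xi$ for both orders.
\end{proof}

\begin{lemma}\label{base}
Let $W$ be an $S_3$-module on which $(t_{a_1},t_{a_2})$ has a joint eigenvalue
$(\lambda,\mu)$, with $1,\lambda,\mu$ distinct. Then $\dim W\geq16$.
\end{lemma}
\begin{proof}
We may assume that $W$ is irreducible. Suppose that $\dim W\leq15$. The spaces
$W_\lambda(a_1)$ and $W_\mu(a_1)$ are $R$-modules without abelian submodules,
and $\mu$, respectively $\lambda$, is among their eigenvalues. We have
$r(W)\geq4$. Otherwise, by Lemma \ref{thin}, both would be
$(\alpha,\beta)$-modules for the same $(\alpha,\beta)$, and Lemma \ref{key}
would give $\lambda=\mu$.

Under the three commuting copies of $B_3$ given by $H_1,H_2,H_3$, the space $W$
is a sum of tensor products of three types. The multiplicities are symmetric,
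because mapping classes permute the handles. Call an unordered triple of types
which occurs simply a \emph{triple}. It contributes to $\dim W$ at least the
product of its dimensions times the number of its orderings. Below, $\pi,\pi'$
denote large types and $\chi,\chi'$ one-dimensional ones. We use two facts.

(a) The types cannot be split into two non-empty classes so that each triple
lies within one class. Indeed, the sum of the isotypic parts in one class would
be the same subspace for $H_1$, $H_2$ and $H_3$. Each generating curve of $S_3$
misses one of these handles, so it would be a proper submodule.

(b) An isotypic part for $H_1$ is a module for the complement of $H_1$ in $S_3$.
If this module has no large type, it is abelian. In that case the two other
entries of every triple containing the given type are equal.

\emph{Case 1: some triple has two large entries.} It must be $(\pi,\pi,\pi)$ or
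$(\pi,\pi,\chi)$ with $\dim\pi=2$, and it contributes $8$ or $12$.

For $(\pi,\pi,\pi)$, fact (a) and $r(W)\geq4$ give another triple containing
$\pi$. It can only be $(\pi,\chi,\chi)$, which contributes $6$. There is no room
for a further non-constant triple, so $r(W)=3$ by (a), a contradiction.

For $(\pi,\pi,\chi)$, fact (a) gives a triple joining a new type to $\pi$ or
$\chi$. It contributes at most $3$, so by (b) it is $(\chi,\chi,\chi')$, and
there are no other triples. By Lemma \ref{inv}(1) we may assume that
$\pi=\pi_{\lambda,\mu}$, $\chi=\chi_\lambda$ and $\chi'=\chi_\mu$. On the
$\chi_\mu$-isotypic part for $H_1$, the nonseparating twists of the complement
act by $\lambda$. So $\kappa=\lambda^{10}$ by (\ref{chain}). Also, $W_\mu(a_1)$
is a $(\mu,\lambda)$-module on which $(t_{a_2},t_{a_3})$ does not have the joint
eigenvalue $\mu\mu$. Lemma \ref{key} gives $\mu=\lambda/\mu$ and
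$\kappa=\mu^4\lambda^6$. Hence $\lambda=\mu^2$ and $\mu^4=1$, so that
$\lambda/\mu=\pm i$. But for this ratio no constituent of dimension at least $2$
contains a one-dimensional type. This contradicts Lemma \ref{inv}(2).

\emph{Case 2: no triple has two large entries.} By (b), every triple with a
large entry has the form $(\pi,\chi,\chi)$. Since $W_\lambda(a_1)$ and
$W_\mu(a_1)$ have large types, there are triples
$(\pi,\chi_\lambda,\chi_\lambda)$ and $(\pi',\chi_\mu,\chi_\mu)$. They
contribute at least $3(\dim\pi+\dim\pi')\geq12$. So they have multiplicity one,
no other triple has a large entry, and we may assume that $\dim\pi=2$.

The $R$-module $W_\lambda(a_1)$ then has $\pi$ as its only large type, with
multiplicity one, and it has the type $\chi_\lambda$. By Lemma \ref{inv}(1),
$\pi=\pi_{\lambda,\mu}$. The module has exactly one constituent of dimension at
least $2$. By Lemma \ref{inv}(2) this constituent is $P_\lambda$, and $\chi_\mu$
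is not a type. So $W_\lambda(a_1)$ is a $(\mu,\lambda)$-module without the joint
eigenvalue $\mu\mu$. Lemma \ref{key} gives $\lambda=\lambda/\mu$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
We show by induction on $h\geq3$ that an $S_h$-module $W$ with
$W'=W_\lambda(a_1)\cap W_\mu(a_2)\neq0$ has dimension at least $4^{h-1}$. The
case $h=3$ is Lemma \ref{base}.

Let $h\geq4$. Then $W'$ is a module for $S_h$ cut along $a_1$ and $a_2$. This
surface has genus at least $2$, and two of its boundary twists act by $\lambda$
and $\mu$. Lemmas \ref{bdry}, \ref{thin} and \ref{key} give $r(W')\geq4$.

Let $\pi$ be a type of $W'$, of any dimension. The $\pi$-isotypic part of $W$
for the handle $H_h$ is a sum of $\dim\pi$ isomorphic $S_{h-1}$-modules. It
meets $W'$ non-trivially, so the induction hypothesis applies to each of them.
Therefore $\dim W\geq r(W')\,4^{h-2}\geq4^{h-1}$.
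\end{proof}

\subsection{Representations with two eigenvalues}

The second half of the proof needs no bound on the dimension.

\begin{proposition}\label{two}
Suppose that $V$ is irreducible, that $\dim V>1$, and that the hypothesis of
Proposition \ref{growth} fails. Then the eigenvalues of $V$ are $1$ and a root
of unity $\mu$ of order $m\in\{2,3,4,5\}$, and $\kappa$ is a power of $\mu$.
\begin{enumerate}
\item If $m\leq4$, then $\rho$ has finite image, and the image of the Torelli
group is abelian of exponent dividing $m$.
\item If $m=5$, then $\kappa=\mu=e^{\pm4\pi i/5}$ and $d_g$ divides $\dim V$.
\end{enumerate}
\end{proposition}

We keep these hypotheses in Lemmas \ref{eig}--\ref{five}.

\begin{lemma}\label{eig}
The eigenvalues of $V$ are $1$ and one other number $\mu$.
\end{lemma}
\begin{proof}
The $t_c$ are not scalar. So if the lemma fails, there are two distinct
eigenvalues $\lambda,\mu\neq1$, and we may assume that $\mu\neq-1$. By
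hypothesis, the $R$-module $V_\mu(a_1)$ has its eigenvalues in $\{1,\mu\}$.

We claim that a type having the eigenvalue $\mu$ has all its eigenvalues in
$\{1,\mu\}$. Suppose not, and consider the isotypic part of such a type for
$H_1$. On it, an eigenvalue of a nonseparating twist of $\Sigma\setminus H_1$
occurs jointly with two distinct eigenvalues of $t_{a_1}$ other than $1$, so it
equals $1$. Thus these twists act trivially there, and $\kappa=1$ by
(\ref{chain}). Moreover there is a non-zero vector $\eta\in V_\mu(a_1)$ fixed by
the twists along $a_2,b_2,e_2,b_3,a_3$. By Lemma \ref{bdry} it is not fixed by
$t_{e_1}$.

For the good chain $(e_2,b_2,e_1)$ of $R$, it follows that $P_1$ is a
constituent of $V_\mu(a_1)$. In particular $\mu\neq\pm i$. Then (\ref{chain})
gives $\mu^4\in\{1,\mu,\mu^2\}$, so $\mu$ has order $3$.

Now consider the action of $B_6$ given by $a_3,b_3,e_2,b_2,e_1$. The vector
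$\eta$ is fixed by $B_5$, so the Hecke algebra module which it generates is a
quotient of the six-dimensional Burau representation, at a primitive sixth root
of unity. The composition factors of the latter are two trivial representations
and a four-dimensional one which remains irreducible under $B_5$. By unitarity
$\eta$ is fixed by $B_6$. This contradiction proves the claim.

Let $U$ be the sum of the spaces $V_\mu(c)$ over the Lickorish curves $c$. If
$c'$ is disjoint from $c$, then $t_{c'}$ preserves $V_\mu(c)$. If $c'$ meets $c$
once, the claim gives $(t_{c'}-1)V_\mu(c)\subset V_\mu(c')$. So $U$ is invariant
and $U=V$. But $V_\lambda(a_1)$ is orthogonal to every $V_\mu(c)$. This follows
from the claim for $c=b_1$, from the hypothesis when $(a_1,c)$ is a good pair,
and it is clear for $c=a_1$. Hence $V_\lambda(a_1)=0$, a contradiction.
\end{proof}

The table and (\ref{chain}) now show that $\kappa$ is a power of $\mu$.

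\begin{lemma}\label{order}
The order $m$ of $\mu$ is at most $5$. If $m\leq4$, then $t_x,t_y,t_z$ commute
for every good lantern. If $m=5$, then $\mu\mu\mu$ and $\mu\mu1$ are patterns.
\end{lemma}
\begin{proof}
Decompose $V$ into irreducible pieces under the seven twists of a good lantern.
On a piece the four boundary twists are scalars. If $k$ of them equal $\mu$,
then $t_xt_yt_z=\mu^k$. The piece has dimension at most $2$, as it is
irreducible under two orthogonal projections.

On a two-dimensional piece, each of $t_x,t_y,t_z$ has both eigenvalues, so
$\mu^{2k}=\mu^3$. Moreover $\mu^k\neq1$. Otherwise $t_xt_y$ would fix a vector
$\eta\neq0$, and either $\eta$ or $(t_y-1)\eta=(t_x^{-1}-1)\eta$ would be a
common eigenvector. These two conditions force $k=4$ and $m=5$. Such a piece
exhibits both patterns on $(u,v,x)$.

It remains to show that $m\leq4$ if all pieces have dimension one. If $j$ of
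$t_x,t_y,t_z$ equal $\mu$ on such a piece, then $\mu^j=\mu^k$. If $m\geq5$ or
$m=\infty$, this forces $j=k$. Summing over the pieces gives
$3\dim V_\mu(u)=4\dim V_\mu(u)$, which is absurd.
\end{proof}

\begin{lemma}\label{finite}
Assertion (1) of Proposition \ref{two} holds.
\end{lemma}
\begin{proof}
If $u$ and $b$ meet once, then $(t_ut_b)^6$ acts on the types
$\chi_1,\pi,\chi_\mu$ by $1,\mu^6,\mu^{12}$. For $m=4$ only $\pi$ occurs, by
Lemma \ref{inv}(2). So for all $m\leq4$, the homomorphism $\rho$ kills the
twists along separating curves of genus one.

Suppose that $\rho$ kills those of genus $k$, where $k+1<g$, and put
$s=\partial S_{k+1}$. Let $s'$ bound the genus $k$ subsurface filled by
$a_2,b_2,e_2,\ldots,a_{k+1},b_{k+1}$. Cutting the region between $s$ and $s'$
along $a_1$ gives a four-holed sphere, and a relation
\[ T_{a_1}^2T_{s'}T_s=T_{\partial H_1}T_{a'}T_{a''}, \]
where $(a_1,a')$ and $(a_1,a'')$ are bounding pairs. Thus
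$t=t_{a'}t_{a''}t_{a_1}^{-2}$ is a lift of $T_s$.

The only Lickorish curve meeting $s$ is $e=e_{k+1}$. It misses $a_1$, and it
meets $a'$ in two points of opposite signs. The two arcs of $e$ are
nonseparating in the two components of $\Sigma\setminus(a_1\cup a')$, since they
are crossed once by $b_{k+1}$ and $b_{k+2}$ respectively. So $e$ and $a'$ are
interior curves of a good lantern, and $t_e$ commutes with $t_{a'}$ by Lemma
\ref{order}. The same holds for $a''$. Hence $t$ commutes with $t_e$, and by
(\ref{equiv}) with the twists along the other Lickorish curves. So $t$ is
scalar. By induction, $\rho$ kills all separating twists.

By theorems of Johnson \cite{J1,J2}, for $g\geq3$ the Torelli group is generated
by finitely many bounding pair maps, and it is abelian modulo the subgroup
generated by separating twists. Since $t_c^m=1$, its image $A$ is finite abelian
of exponent dividing $m$. The normal closure of the $m$-th power of a primitive
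transvection in $Sp(2g,\Z)$ is the level $m$ congruence subgroup \cite{Me}. So
$\rho(M_g)/A$ is a quotient of $Sp(2g,\Z/m)$.
\end{proof}

\begin{lemma}\label{five}
If $m=5$, then $\kappa=\mu=e^{\pm4\pi i/5}$, and
\begin{equation}\label{fib}
\begin{array}{c}
\mbox{the constituents are among }E,\ \chi_\mu,\ P_\mu,\\
\mbox{on which }t_xt_{x'}\mbox{ equals }1,\ \mu,\ \mu^2\mbox{ respectively.}
\end{array}
\end{equation}
\end{lemma}
\begin{proof}
Write $\kappa=\mu^\ell$. By (\ref{chain}), $t_xt_{x'}$ is a power of $\mu$ on
each isotypic part, and the exponent must be $0$, $1$ or $2$ modulo $5$. The
exponents are as follows, with a dash for an excluded constituent.
\[
\begin{array}{c|ccccc}
\ell&\chi_1&P_1&E&P_\mu&\chi_\mu\\ \hline
0&0&-&1&-&2\\
1&-&-&0&2&1\\
2&-&2&-&1&0\\
3&2&1&-&0&-\\
4&1&0&2&-&-
\end{array}
\]
By Lemma \ref{order} and symmetry, $(t_u,t_v,t_x)$ takes each of the values
$(1,\mu,\mu)$, $(\mu,\mu,\mu)$ and $(\mu,\mu,1)$. These exclude $\ell=0$,
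$\ell=3$ and $\ell=4$ respectively.

Suppose that $\ell=2$. The pattern $\mu\mu\mu$ shows that $P_\mu$ occurs. On its
isotypic part $t_x$ takes both values, since $x$ and $x'$ can be exchanged. So
$1\mu1$ is a pattern, and $U=V_1(u)\cap V_1(v)$ is non-zero. This space lies in
the $P_1$-isotypic part, so $t_x=\mu$ on $U$ and $111$ is not a pattern. In a
good lantern, Lemma \ref{half} gives $t_y=t_z$ and $t_at_w=\mu t_y^2$ on $U$. On
a joint eigenvector this forces $t_y=t_z=1$, and $t_w=1$ or $t_a=1$. Then
$(u,w,y)$ or $(u,a,z)$ has the pattern $111$, a contradiction.

So $\ell=1$, which gives (\ref{fib}). The pattern $1\mu\mu$ shows that $P_\mu$
occurs. In it, the lines fixed by $t_u,t_b,t_v$ are independent, and unit
vectors on them have Gram determinant $1-2|1-\mu|^{-2}$. This is positive only
for $\mu=e^{\pm4\pi i/5}$.
\end{proof}

Fix such a $\mu$. A \emph{Fibonacci system} of genus $h\geq1$ is a projective
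unitary representation of $M_h$, possibly zero or reducible, together with lifts
$t_c$ which satisfy (\ref{equiv}) and have their eigenvalues in $\{1,\mu\}$. For
$h\geq2$ we require (\ref{fib}), and for $h=1$ we require that the only type be
$\pi_{1,\mu}$. The next lemma completes the proof of Proposition \ref{two}.

\begin{lemma}\label{unique}
The dimension of a Fibonacci system of genus $h$ is a multiple of $d_h$. Two
systems with the same $h$, $\mu$ and dimension are unitarily equivalent.
\end{lemma}
\begin{proof}
Both claims are clear for $h=1$. Let $V$ be a system of genus $h\geq2$ and let
$a$ be a nonseparating curve.

By (\ref{fib}), $t_c=t_{c'}$ on $V_1(a)$ whenever $(a,c,c')$ bounds a good pair
of pants. Cut $\Sigma_h$ along $a$ and cap off the two boundary circles. By the
Birman exact sequence, the kernel of the resulting map of mapping class groups
onto $M_{h-1}$ is generated by the boundary twists and the pushing maps
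$T_cT_{c'}^{-1}$ of this form. So $V_1(a)$ is a projective representation of
$M_{h-1}$, and the restriction of $t_c$ depends only on the image of $c$ in
$\Sigma_{h-1}$. For $h\geq3$ it is therefore a Fibonacci system.

Let $n_h,n_{h-1},n_{h-2}$ be the dimensions of $V$, $V_1(u)$ and
$V_1(u)\cap V_1(v)$, for a good pair $(u,v)$. Let $k_\chi,k_P,k_E$ be the
multiplicities of the three constituents. Then
\[ n_h=k_\chi+3k_P+2k_E,\qquad n_{h-1}=k_P+k_E,\qquad n_{h-2}=k_E. \]
The patterns $\mu\mu1$ and $1\mu\mu$ have multiplicities $k_\chi/2+k_E$ and
$k_P$, and these must be equal. Hence
\[ n_h=5k_P=5n_{h-1}-5n_{h-2}. \]
If $h=2$, then $x$ and $x'$ are isotopic, so $k_\chi=0$ and $n_1=2n_0$. Thus
$V_1(a)$ has no type $\chi_\mu$, and it is a Fibonacci system in this case too.
Iterating the descent gives $n_h=n_0d_h$.

Let $V'$ be a second system of the same dimension. We use the same notation for
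the operators on $V$ and $V'$, and write $p_c$ for the orthogonal projection
onto the $1$-eigenspace of $t_c$. Take $a=a_1$. By induction there is a unitary
map $\theta_a:V_1(a)\to V'_1(a)$ which commutes with $t_c$ for all good pairs
$(a,c)$. The intersection graph of the Lickorish curves is a tree. Moving away
from $a$ along its edges $(c,c')$, define
\[ \theta_{c'}=(t_ct_{c'})\,\theta_c\,(t_ct_{c'})^{-1}:V_1(c')\to V'_1(c'). \]
By (\ref{equiv}), $\theta_c$ commutes with $p_{c'}$ whenever $(c,c')$ is a good
pair. We claim that, for all Lickorish curves $c,c'$,
\begin{equation}\label{gram}
p_{c'}\theta_c=\theta_{c'}p_{c'}\quad\mbox{on }V_1(c).
\end{equation}

If $c$ and $c'$ are adjacent, then $V_1(c)$ and $V_1(c')$ lie in the
$\pi$-isotypic part for this pair. The isomorphism
$t_ct_{c'}:V_1(c)\to V_1(c')$ and its inverse are then multiples of $p_{c'}$ and
$p_c$, by non-zero scalars depending only on $\mu$. This gives (\ref{gram}).

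For larger distances we use induction. Let $c''$ be the neighbor of $c$ on the
path to $c'$. Every vector of $V_1(c)$ has the form $p_c\eta$ with
$\eta\in V_1(c'')$, and
\[ p_{c'}\theta_cp_c\eta=p_{c'}p_c\theta_{c''}\eta=p_c\theta_{c'}p_{c'}\eta
=\theta_{c'}p_{c'}p_c\eta . \]
This proves (\ref{gram}).

By (\ref{gram}), the $\theta_c$ preserve the inner products between the spaces
$V_1(c)$. So they combine into a unitary map $\sum V_1(c)\to\sum V'_1(c)$ which
commutes with all the $p_c$. The orthogonal complement of either sum is a system
with $n_0=0$, so it is zero. The map is the required equivalence.
\end{proof}

{\em End of the proof of Theorem \ref{class}.}
Let $\dim V<4^{g-1}$. Suppose first that $\rho$ is twisted, so that $g=3$. In
the pants decomposition dual to the complete graph on four vertices, any two of
the six curves form a good pair. So lifts of their twists anticommute pairwise.
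Each joint eigenspace of the six squares is a module over the complex Clifford
algebra on six generators, and has dimension divisible by $8$. Since
$\dim V<16$, the squares are scalar. The quotient of $M_g$ by the squares of
nonseparating twists is $Sp(2g,\Z/2)$ by \cite{Hu}, so the image is finite.

Next, \emph{a projective unitary representation of $M_g$, $g\geq2$, has finite
image if all its irreducible summands do}. Indeed, a finite index subgroup then
acts by scalars on each summand. For summands $V_i,V_j$ of dimensions $n_i,n_j$,
the ratio $\det_{V_i}^{n_j}/\det_{V_j}^{n_i}$ is a character of $M_g$, so it has
finite order. Hence the ratios of the scalars have bounded order.

Now let $\rho$ be untwisted with infinite image. By Proposition \ref{growth},
Proposition \ref{two} applies to every irreducible summand of dimension greater
than one. Summands of dimension one have $t_c=1$ and $\kappa=1$. Some summand has
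infinite image, so it has $m=5$, and $\kappa$ has order $5$. The scalar $\kappa$
is common to all summands, so all of them have $m=5$ and $\mu=\kappa$. Thus $V$
is a Fibonacci system.

This applies in particular to $\Phi_g$ and $\overline{\Phi}_g$. They are
therefore Fibonacci systems of dimension $d_g$, one for each of the two values
of $\mu$. By Lemma \ref{unique}, $V$ is a multiple of one of them. The converse
is clear. \qed

\section{Proof of Theorem \ref{Ng}}

The representation $\Phi_g$ gives $N_g<d_g$, and for $g\geq3$ the opposite bound
follows from Theorem \ref{class}. It remains to show that $\rho:M_2\to PU(V)$
has finite image when $\dim V\leq4$. As above, we may assume that $V$ is
irreducible.

Suppose that $\rho$ is untwisted. If all types are one-dimensional, then all the
$t_c$ coincide and $\rho$ is trivial. Otherwise consider the decomposition of
$V$ under $H_1$ and $H_2$. It is symmetric, so it is $\pi\otimes\pi$ or
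$(\pi\otimes\chi)\oplus(\chi\otimes\pi)$, with $\dim\pi=2$ and $\dim\chi=1$.

The operator $j=(t_{a_1}t_{b_1})^3(t_{a_2}t_{b_2})^{-3}$ lifts the hyperelliptic
involution, which fixes every curve. By (\ref{equiv}) it is scalar. Exchanging
the two handles conjugates $j$ to $j^{-1}$, so $j^2=1$ and
$(t_{a_1}t_{b_1})^6=(t_{a_2}t_{b_2})^6$. For both decompositions it follows that
this operator is scalar. So $\rho$ kills the separating twists, which generate
the Torelli group in genus $2$ \cite{Po}. Thus $\rho$ factors through
$Sp(4,\Z)$. This group has property $F_n$ for every $n$, by Margulis's
superrigidity theorem (see \cite{Mar} and \cite[Section 1]{F2}).

Suppose now that $\rho$ is twisted, and let $t$ be a lift of $T_{a_1}$. Lifts of
the mapping classes supported away from $a_1$ commute with $t$ up to sign. So
they preserve the eigenspaces of $t^2$. These have even dimension, because a
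lift of $T_{a_2}$ anticommutes with $t$. If $t^2$ is scalar, the image is finite
by \cite{Hu}.

Otherwise $t^2$ has two eigenspaces, both of dimension $2$. On each of them a
lift of $T_{a_2}$ exchanges the two eigenlines of $t$, so its square is scalar
there. Since $T_{b_2}$ is conjugate to $T_{a_2}$ by a mapping class supported
away from $a_1$, we get $\rho(T_{a_2}^2)=\rho(T_{b_2}^2)$. It follows that all
squares of nonseparating twists have the same image, which is central. By
\cite{Hu} the center of $\rho(M_2)$ has finite index, so by Schur's theorem its
commutator subgroup is finite. Its abelianization is finite as well, and hence
$\rho(M_2)$ is finite. \qed

\section{Proof of Corollary \ref{min}}

We use the following result of \cite{LS,TZ}. For $g\geq3$, the least degree of a
non-trivial projective representation is $(2^g-1)(2^g-2)/6$ for $Sp(2g,\Z/2)$
and $(3^g-1)/2$ for $Sp(2g,\Z/3)$, and both degrees are attained by linear
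representations. Theta functions of level $2$ give a non-trivial projective
representation of $M_g$ of dimension $2^g$. So the stated values are attained.

For the lower bounds we may assume that $V$ is irreducible and that
$1<\dim V<4^{g-1}$, because $M_g$ is perfect. The representation is untwisted,
since either it is linear or $g\geq4$. So Proposition \ref{two} applies. If
$\rho$ is linear, the normalized lifts are the images of the twists, and
$\kappa=1$.

If $m=5$, then $\kappa\neq1$ and $\dim V\geq d_g>2^g$.

If $m=4$, the only type is $\pi_{1,\mu}$, so the $g$ handles give
$\dim V\geq2^g$. Lemma \ref{key}, applied to the $R$-module $V_\mu(a_1)$, gives
$\kappa=\mu^6=-1$. So $\rho$ is not linear.

If $m=2$, then $\rho$ factors through $Sp(2g,\Z/2)$ by \cite{Hu}. Hence
$\dim V\geq(2^g-1)(2^g-2)/6$, which exceeds $2^g$ for $g\geq4$.

It remains to prove that $\dim V\geq(3^g-1)/2$ when $m=3$. The image $A$ of the
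Torelli group is an elementary abelian $3$-group, and $\rho(M_g)/A$ is a
quotient of $Sp(2g,\Z/3)$. If $A$ is trivial we are done. Otherwise let
$\tilde A$ be the preimage of $A$ in $U(V)$.

Suppose that the center of $\tilde A$ contains a non-scalar element. Then
$Sp(2g,\Z/3)$ permutes the isotypic components of this center transitively and
non-trivially. So there are more than $(3^g-1)/2$ of them.

Suppose that the center consists of scalars. Then the commutator is a symplectic
form on $A\cong(\Z/3)^{2k}$, and $3^k$ divides $\dim V$. The group
$Sp(2g,\Z/3)$ acts on $A$ preserving this form. The action is non-trivial,
because bounding pair maps generate $A$ and are conjugate to their inverses.
Since $PSp(2g,\Z/3)$ is simple, comparing orders gives $k\geq g$. So
$\dim V\geq3^g$. \qed

\end{document}
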